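\documentclass[twoside, 12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb,mathptmx}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\renewcommand{\AA}{{\mathbb A}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{The Miyaoka--Yau inequality in higher dimensions\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the sharp Miyaoka--Yau inequality for two classes of canonically polarized varieties in characteristic $p$ that lift modulo $p^2$. The first consists of all threefolds, provided $p$ is large compared with an integer $m$ for which $mK_X$ is very ample. The second consists of varieties of any dimension with nef or almost nef cotangent bundle, provided $p$ is large compared with the dimension. The main tool is a Bogomolov--Sommese vanishing theorem on subvarieties which need be neither smooth nor liftable.
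\end{abstract}

\section*{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ with ample canonical divisor $K$. Over the complex numbers Yau \cite{Ya} proved that
\begin{equation}\tag{MY}
2(n+1)\,c_2(X)K^{n-2}\ge nK^n,
\end{equation}
with equality for ball quotients. In characteristic $p$ this fails in every dimension $n\ge 2$ (see Example \ref{Szpiro}). Using the Higgs--de Rham sequences of \cite{La1} and \cite{LSZ}, Langer \cite{La2} proved Bogomolov's inequality for semistable Higgs sheaves on varieties that lift modulo $p^2$. He deduced (MY) for liftable surfaces when $p\ge 3$. In higher dimensions the inequalities known to us in characteristic $p$ have Miyaoka's surface constant or a weaker one (see \cite[Section 6]{La3} and \cite[Section 5]{Zh}).

The obstacle is the following. Simpson \cite{Si} observed that (MY) is Bogomolov's inequality for the system of Hodge sheaves $\Omega_X\oplus\cO_X$. For $n\ge 3$ the semistability of this system is deduced from the existence of a K\"ahler--Einstein metric. Algebraic proofs of the corresponding fact for K-semistable Fano varieties in characteristic zero have just been found \cite{F1,F2}, but we know of none for ample $K$.

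We prove (MY) for liftable $X$ in the following two cases:
\begin{enumerate}
\item $n=3$, $mK$ is very ample and $p>p_1(m)$ (Theorem \ref{threefolds});
\item $n$ is arbitrary, $\Omega_X$ becomes nef after twisting by $K/(n+1)^2$, and $p>p_0(n)$ (Theorem \ref{MY-nef}).
\end{enumerate}
The second case follows from a lower bound for slopes of quotients of $\Omega_X$ (Theorem \ref{slope}). For nef $\Omega_X$ it says that $\Omega_X$ is semistable up to an error tending to $0$ as $p$ grows.

The bounds on $p$ do not depend on $K^n$, and $X$ is not assumed to lift to characteristic zero. So these results do not follow from Yau's theorem by a boundedness argument. Conversely, by reduction modulo $p$ they give an algebraic proof of Yau's inequality for all canonically polarized complex threefolds. We do not prove (MY) for all liftable varieties of dimension $n\ge4$, and our bounds on $p$ are much larger than $n$.

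A destabilizing subsheaf of rank $q$ gives a line bundle $A\subset\Omega_X^q$ of large degree. We show that $A$, corrected by the zeros of this inclusion, is big on a suitable subvariety of dimension $q+1$. We then exclude this by a vanishing theorem. For surfaces this scheme goes back to Bogomolov and Miyaoka \cite{Mi}. Section 1 provides the uniform bounds that we need, Section 2 the vanishing theorem, and Section 3 the criteria for bigness. The main results are proven in Sections 4 and 5.

\subsection{Notation}

We work over an algebraically closed field $k$ of characteristic $p>0$. Our statements are insensitive to extending $k$, so we assume it uncountable. Varieties are integral and projective. A variety is \emph{liftable} if it is smooth and has a flat lifting to $W_2(k)$. We write $F$ for the absolute Frobenius morphism and $K$ for $K_X$. We often omit pull-backs and restrictions of Cartier divisors.

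Let $Y$ be a normal variety of dimension $d$. By $\Omega_Y^{[i]}$ we denote the sheaf of $i$-forms regular on the smooth locus. For a Weil divisor $L$ we treat $\cO_Y(L)$ and $\Omega^{[i]}_Y(L)$ as reflexive sheaves of rational functions and rational forms. We call $L$ \emph{big} if a positive multiple of $L$ is linearly equivalent to the sum of an ample and an effective divisor. A Cartier divisor $B$ is \emph{separating} if it has sections $s_0,\dots,s_d$ such that the $x_i=s_i/s_0$ form a separating transcendence basis of $k(Y)$.

For a vector bundle $V$ and a $\QQ$-divisor $D$ we say that $V\langle D\rangle$ is \emph{nef} if $\cO_{\PP(V)}(1)+D$ is nef. Slopes are taken with respect to $K$.

\section{Sections of bounded degree}

We first state the two known results through which liftability enters. Then we use the Cartier operator to produce sections whose degree is bounded independently of the volume.

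\subsection{Liftable varieties}

\begin{Theorem}[{\cite[Theorem 2.1 and Corollary 2.8]{DI}}]\label{DI}
Let $X$ be liftable of dimension $n<p$.
\begin{enumerate}
\item For every $q$ there is a morphism $\Omega_X^q[-q]\to F_*\Omega_X^\bullet$ in the derived category of $\cO_X$-modules which induces the Cartier isomorphism $C^{-1}$ on $\cH^q$.
\item If $L$ is ample then $H^i(X,K+L)=0$ for $i>0$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[{\cite[Theorem 7]{La2}}]\label{Bogomolov}
Let $X$ be liftable of dimension $n\ge2$ and let $H$ be ample. If $(\cE,\theta)$ is a slope $H$-semistable torsion free Higgs sheaf of rank $r\le p$ then $(2rc_2(\cE)-(r-1)c_1(\cE)^2)H^{n-2}\ge0$.
\end{Theorem}

By \cite[Corollary 3.5]{La1} this applies to semistable systems of Hodge sheaves.

\subsection{The Cartier operator}

The next two lemmas are elementary variants of arguments from the theory of test ideals (cf.\ \cite{HH} and \cite{Mu}).

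Let $B$ be a separating divisor on a normal variety $Y$ of dimension $d$. We can assume that $B=\dv(s_0)$, so that $1,x_1,\dots,x_d\in H^0(Y,B)$. Set $dx=dx_1\wedge\dots\wedge dx_d$. For a fixed $e$, every $u\in k(Y)$ has a unique expansion
\begin{equation}\label{expansion}
u=\sum_{0\le\alpha_i<p^e}x^\alpha u_\alpha^{p^e}.
\end{equation}
The coefficients are given by the iterated Cartier operator:
$$u_\alpha\,dx=C^e(x^{\alpha^*}u\,dx),\qquad \alpha_i^*=p^e-1-\alpha_i.$$
Since $x^{\alpha^*}\in H^0(Y,dp^eB)$, for every Weil divisor $L$ we have
\begin{equation}\label{root}
u\,dx\in H^0(\omega_Y(p^eL))\quad\Longrightarrow\quad u_\alpha\,dx\in H^0(\omega_Y(L+dB)).
\end{equation}

\begin{Lemma}\label{Cartier}
Let $Y$ and $B$ be as above.
\begin{enumerate}
\item If $L$ is a big Weil divisor then $H^0(\omega_Y(L+dB))\ne0$.
\item If $B$ is ample then there is a non-zero $g\in H^0(\omega_Y((d+1)B))$ such that
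$$g:H^i(Y,-bB)\to H^i(\omega_Y((d+1-b)B))$$
is zero for all $i<d$ and $b\ge1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For large $e$ the sheaf $\omega_Y(p^eL)$ has a non-zero section, so the first part follows from (\ref{root}).

For $i<d$ the cohomology sheaves $\cH^{-i}(\omega_Y^\bullet)$ of the dualizing complex are torsion. Choose a non-zero $c\in H^0(Y,j_0B)$ annihilating them. By duality and Serre's vanishing, for large $j$ the dual of $H^i(Y,-jB)$ is $H^0(\cH^{-i}(\omega_Y^\bullet)(jB))$. So multiplication by $c$ is zero on $H^i(Y,-jB)$ for $i<d$ and large $j$.

Take $e$ large and a non-zero $\theta\in H^0(\omega_Y((p^e-j_0)B))$. Write $c\theta=u\,dx$, choose $\alpha$ with $u_\alpha\ne0$, and set $g=u_\alpha dx$. For a local section $f$ of $\cO_Y(-bB)$ we have $gf=C^e(x^{\alpha^*}\theta\, c\,f^{p^e})$. Hence multiplication by $g$ factors through multiplication by $c$ on $H^i(Y,-bp^eB)$.
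\end{proof}

In particular, if $K$ is ample and $mK$ is separating then $|jK|\ne\emptyset$ for all $j\ge nm+2$.

\begin{Lemma}\label{mobile}
Let $H$ be a separating divisor on a smooth variety $X$ of dimension $n$. Let $\pi:X'\to X$ be a birational morphism with $X'$ normal, and let $L$ be an ample Cartier divisor on $X'$. Set $G=K+\pi_*L+(n+1)H$. Then $|G|$ defines a generically unramified map. If $X''\to X'$ is a normal birational model on which the mobile part $P$ of $|G|$ is base point free, then $|P+nH-L|\ne\emptyset$.
\end{Lemma}

\begin{proof}
We use the above notation for $B=H$ and take $K=\dv(dx)$. Let $\cO(P)$ be the sheaf generated by the rational functions in $H^0(X,G)$. Fix a Cartier divisor $D$ on $X'$ with $\cO(-D)dx\subset\omega_{X'}$, and let $u\in H^0(X',p^eL-D)$.

By (\ref{root}) all $u_\alpha$ lie in $H^0(X,G-H)$. So $H^0(X,G)$ contains $u_\alpha$ and all $x_iu_\alpha$, which gives the first assertion. By (\ref{expansion}) we have $u\in H^0(X'',p^e(P+nH))$. For large $e$ the divisor $p^eL-D$ is globally generated, and hence $p^eL-D\le p^e(P+nH)$. Dividing by $p^e$ and passing to the limit gives $L\le P+nH$.
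\end{proof}

\begin{Lemma}\label{separating}
For every $n\ge 2$ there is an integer $m$ such that $mK$ is separating on every liftable $n$-fold with $K$ ample and $p>2\cdot n!$.
\end{Lemma}

\begin{proof}
Suppose that the map $\varphi$ given by $|jK|$ has an image of dimension $e$. This image has degree at least $h^0(jK)-e$. If $P$ is the free mobile part on a birational model then $P^eK^{n-e}\le j^eK^n$. Hence
$$h^0(jK)\le j^eK^n/\delta+n,$$
where $\delta=\deg\varphi$ if $e=n$ and $\delta=1$ otherwise.

By Theorem \ref{DI} we have $\chi(jK)=h^0(jK)$ for $j\ge2$. So the values of the polynomial $\chi(jK)/K^n$ at $j=2,\dots,n+2$ are bounded in terms of $n$, and so are its coefficients. Its leading coefficient is $1/n!$. Therefore for some $m>2\cdot n!$ depending only on $n$ we have $h^0(mK)>m^nK^n/(2\cdot n!)+n$. For $j=m$ this forces $e=n$ and $\delta<2\cdot n!<p$, so $\varphi$ is separable onto its image.
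\end{proof}

\section{A Bogomolov--Sommese vanishing theorem}

Over the complex numbers $\Omega^q_Y$ contains no big line bundle if $q<\dim Y$. In characteristic $p$ this is false (see \cite{Ka} for a discussion of surfaces). Raynaud's argument in \cite{DI} treats ample line bundles on liftable varieties. Here we treat line bundles that are big with a small margin, and we require only that the form comes from a liftable variety.

Let $X$ be liftable of dimension $n<p$ and let $A$ be a divisor on $X$. Let $\sigma\in H^0(\Omega_X^q(-A))$ and let $I\subset\cO_X$ be the ideal of its zero scheme. Let $f:Y\to X$ be a morphism from a normal variety of dimension $d=q+1$. Assume that the pull-back $\sigma_Y$ of $\sigma$, as a twisted differential form on $Y$, is non-zero. We set
$$A_Y=f^*A+E_Y,$$
where $E_Y$ is the divisorial part of the subscheme defined by $I\cdot\cO_Y$.

\begin{Theorem}\label{BS}
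There is a constant $\gamma(d)$, depending only on $d$, with the following property. Let $B$ be an ample separating divisor on $Y$ with $|B-K_Y|\ne\emptyset$. If $uA_Y-B$ is big for a positive integer $u$ then $p\le\gamma(d)u^2$.
\end{Theorem}

\begin{proof}
We can assume that the support of $A$ does not contain $f(Y)$. Then $\sigma_Y$ is a rational form lying in $H^0(\Omega_Y^{[q]}(-A_Y))$.

\medskip\noindent\emph{Step 1: a de Rham class.}
Tensor the morphism of Theorem \ref{DI} with $I(-A)$. Both complexes have locally free terms, and $F^*I$ is the Frobenius power $I^{[p]}$. So $\sigma$ gives a class in $\HH^q(X,I^{[p]}\Omega_X^\bullet(-pA))$ which is locally $C^{-1}\sigma$. Pulling back forms, we obtain
$$\eta\in\HH^q(Y,\Omega_Y^{[\bullet]}(-pA_Y)).$$
The image of $\eta$ in the de Rham cohomology of the field $k(Y)$ is $C^{-1}\sigma_Y$, which is non-zero. We will show that for large $p$ the class $\eta$ is killed by allowing poles, which is a contradiction.

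\medskip\noindent\emph{Step 2: auxiliary divisors.}
Fix $R\in|B-K_Y|$. Each $dx_i$ has poles bounded by $2B$. So
$$W=\dv(dx)+2dB+R$$
is an effective divisor in $|(2d+1)B|$. Wedging a regular form with complementary products of the $dx_i$ shows that
\begin{equation}\label{frame}
\Omega_Y^{[i]}\subset\bigoplus_{|J|=i}\cO_Y(W)\,dx_J .
\end{equation}
In particular, a non-zero coefficient of $\sigma_Y$ gives a divisor $Z\in|W-A_Y|$.

Let $\Gamma\in|(d+2)B|$ be the sum of $R$ and the divisor of the section $g$ from Lemma \ref{Cartier}. If $G\sim-bB$ with $b\ge1$, the inclusion $\cO_Y(G)\subset\cO_Y(G+\Gamma)$ induces zero on $H^i$ for all $i<d$.

Set $\ell=(d+2)u$. We can assume $p\ge\ell$. For $\ell'\ge\ell$ the divisor $\ell'A_Y-(d+2)B$ is big, so $|\ell'A_Y-B|\ne\emptyset$ by Lemma \ref{Cartier}. Write $p=(a-1)\ell+\ell'$ with $a=\lfloor p/\ell\rfloor$ and $\ell\le\ell'<2\ell$. Choose $D_0\in|\ell A_Y-B|$ and $D_1\in|\ell'A_Y-B|$, and set
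$$D=(a-1)D_0+D_1,\qquad S=D_0+D_1+(\ell+\ell')Z+W+\Gamma.$$
Then $D\sim pA_Y-aB$ and $S\sim sB$ with $s\le3(\ell+1)(2d+1)$. The support of $S$ contains that of $D+W+\Gamma$.

\medskip\noindent\emph{Step 3: killing the class.}
For $0\le i,j\le d$ set
$$G_{ij}=-pA_Y+D+W+j\Gamma+i(S+W),\qquad \cC_j^i=\bigoplus_{|J|=i}\cO_Y(G_{ij})\,dx_J.$$
By (\ref{frame}) the derivations $\partial/\partial x_l$ map $\cO_Y$ to $\cO_Y(W)$. They kill $p$-th powers, and $G_{ij}+pA_Y$ is supported on $S$. Applying the Leibniz rule at points of codimension one, we see that they map $\cO_Y(G_{ij})$ to $\cO_Y(G_{i+1,j})$. Hence
$$\Omega_Y^{[\bullet]}(-pA_Y)\subset\cC_0^\bullet\subset\cC_1^\bullet\subset\dots\subset\cC_d^\bullet$$
are subcomplexes of the complex of rational forms.

We have $G_{ij}\sim-b_{ij}B$, where
$$b_{ij}=a-(2d+1)-j(d+2)-i(s+2d+1).$$
For a suitable $\gamma(d)$ and $p>\gamma(d)u^2$, all $b_{ij}$ are positive. Then every map $H^{q-i}(\cC_j^i)\to H^{q-i}(\cC_{j+1}^i)$ is zero. So a class in $\HH^q(\cC_j^\bullet)$ that comes from the subcomplex $\cC_j^{\ge i}$ maps to a class that comes from $\cC_{j+1}^{\ge i+1}$. After $d=q+1$ steps the image of $\eta$ comes from $\HH^q(\cC_d^{\ge q+1})=0$. This contradicts Step 1.
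\end{proof}

\section{Two criteria for bigness}

The results of this section hold in any characteristic. They use Okounkov bodies, for which we refer to \cite{LM}. The first one reduces for $r=1$ to Siu's criterion \cite[Theorem 2.2.15]{Laz}.

Let $X$ be a normal variety of dimension $n$. Consider a base point free subsystem of a linear system $|P|$ that defines a generically unramified morphism. By Bertini's theorem \cite{Jo}, the intersection of fewer than $n$ general members is irreducible and generically reduced. We give it the reduced structure.

\begin{Lemma}\label{Siu}
Let $1\le r<n$ and let $Y$ be the intersection of $r-1$ general members. Let $L$ be a nef and big $\QQ$-divisor and let $t>0$ be rational. If
$$nt\,PL^{n-1}<rL^n$$
then $(L-tP)|_Y$ is big.
\end{Lemma}

\begin{proof}
Suppose that $(L-tP)|_Y$ is not big. Take general sections $t_0,\dots,t_r$ of the system and set $Y_i=\{t_1=\dots=t_i=0\}$, with $Y_0=X$ and $Y_{r-1}=Y$. Complete these to an admissible flag at a general point of $Y_r$, and let $\nu=(\nu_1,\dots,\nu_n)$ be its valuation. Let $\Delta\subset\RR^n$ be the Okounkov body of $L$. Let $\Delta'\subset\RR^{n-1}$ be that of $L$ on the normalization of $Y_1$. Then
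$$\vol\Delta=L^n/n!,\qquad\vol\Delta'=PL^{n-1}/(n-1)!.$$

For $i\le r$ the divisor of $t_i$ on the normalization of $Y_{i-1}$ is prime. Let $s$ be a non-zero section of $jL$, with valuation $\nu$. By successive division and restriction, $s$ gives a non-zero section of $jL-(\nu_1+\dots+\nu_r)P$ on the normalization of $Y$. Since $P|_Y$ is big, our assumption implies $\nu_1+\dots+\nu_r\le jt$. So
\begin{equation}\label{simplex}
\Delta\subset\{y_1+\dots+y_r\le t\}.
\end{equation}

Let $\Sigma\subset\RR^{r-1}\times\{0\}\subset\RR^{n-1}$ be the simplex spanned by $0$ and the first $r-1$ basis vectors. Multiplying $s/t_1^{\nu_1}$ by $t_0^{\nu_1},t_2^{\nu_1},\dots,t_r^{\nu_1}$ and restricting to $Y_1$, we see that $(\nu_2,\dots,\nu_n)+\nu_1\Sigma\subset j\Delta'$. By convexity, the slice $\Delta_y$ of $\Delta$ at $y_1=y$ satisfies
\begin{equation}\label{sum}
\Delta_y+y\Sigma\subset\Delta'.
\end{equation}

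Fix $0\le y<t$. Let $\Phi\subset\RR^{r-1}$ be a fibre of the projection of $\Delta_y$ onto the last $n-r$ coordinates. By (\ref{simplex}) we have $\Phi\subset(t-y)\Sigma$. By (\ref{sum}) the corresponding fibre of $\Delta'$ contains
$$\Phi+y\Sigma\supset\frac{t}{t-y}\,\Phi.$$
Hence $\vol\Delta_y\le(1-y/t)^{r-1}\vol\Delta'$. Integrating over $y$ gives $\vol\Delta\le(t/r)\vol\Delta'$, that is, $rL^n\le nt\,PL^{n-1}$.
\end{proof}

The second criterion is related to Diskant's inequality (cf.\ \cite{BFJ}). It does not require $L$ to be nef and it does not involve $L^3$.

\begin{Lemma}\label{Diskant}
Let $H$ be an ample divisor on a smooth threefold. Let $L$ be a divisor with a positive multiple linearly equivalent to a prime divisor. Set $a=H^2L/H^3$ and $b=HL^2/H^3$. If $0<\tau<1/a$ and $H-\tau L$ is not big then
$$a^2(1-\tau a)^3\le a^2-b.$$
\end{Lemma}

\begin{proof}
By homogeneity we can assume that $L=T$ is prime. The assertion is trivial for $b\le0$, so let $b>0$. Slicing the Okounkov body of $H$ along $T$ (see \cite[Section 4.3]{LM}) and bounding restricted volumes by volumes on $T$, we get
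$$H^3\le3\int_0^\tau\vol((H-sT)|_T)\,ds.$$
For a divisor $G$ on a surface, the Zariski decomposition and the Hodge index theorem on a resolution give $\vol(G)\le(GH)^2/H^2$. Hence
$$1\le3\int_0^\tau\frac{(a-sb)^2}{a}\,ds=\frac{a^3-(a-\tau b)^3}{ab}.$$
So $(a-\tau b)^3\le a(a^2-b)$. The Hodge index theorem also gives $b\le a^2$, so $a-\tau b\ge a(1-\tau a)$.
\end{proof}

\section{Varieties with almost nef cotangent bundle}

In this section and the next, $X$ is a liftable variety of dimension $n\ge2$ with $K$ ample.

Let $N\subset\Omega_X$ be a saturated subsheaf of rank $q$, with $0<q<n$. We set
$$r=n-q,\qquad A=c_1(N),\qquad M=K-A=c_1(\Omega_X/N).$$
The determinant of $N$ gives $\sigma\in H^0(\Omega_X^q(-A))$. Its zero scheme has codimension at least $2$. If $I$ is the ideal of this scheme then wedging with $\sigma$ gives a surjection $\Omega_X^r\to I(M)$.

\begin{Theorem}\label{slope}
For every $n$ and every rational $0<\delta<1/n$ there is a constant $p(n,\delta)$ with the following property. Assume that $p>p(n,\delta)$ and that $\Omega_X\langle cK\rangle$ is nef for a rational $0\le c\le1/n$. Then every non-zero torsion free quotient of $\Omega_X$ has slope at least
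$$\left(\frac1n-c-\delta\right)K^n.$$
\end{Theorem}

\begin{proof}
Suppose that for some $N$ we have $MK^{n-1}<r(1/n-c-\delta)K^n$. We call a number \emph{bounded} if it is bounded in terms of $n$ and $\delta$. We need to show that $p$ is bounded. We can assume $p>2\cdot n!$ and take $m$ from Lemma \ref{separating}. Set $C=2+(n+1)m$ and fix a bounded integer $h>2C/\delta$.

\medskip\noindent\emph{Step 1: a linear system of bounded degree.}
Let $\pi:X'\to X$ be the normalized blow up of $I$, with $I\cdot\cO_{X'}=\cO(-E)$. The line bundle $M'=\pi^*M-E$ is a quotient of $\pi^*\Omega_X^r$. Tensor products of nef bundles are nef \cite{Ba}, so $M'+rcK$ is nef. Since $M'$ is $\pi$-ample, the divisor
$$L=hM'+bK,\qquad b=\lfloor hrc\rfloor+1,$$
is ample. Lemma \ref{mobile} with $H=mK$ gives
$$G=hM+(b+C-1)K$$
and a model $X''$ with free mobile part $P$ such that $|P+nmK-L|\ne\emptyset$.

We also have $(M'+rcK)K^{n-1}<K^n$. By Siu's criterion $nK-(M'+rcK)$ is big, so $nK-M$ is big on $X$. By Lemma \ref{Cartier} we get $|(n+1+nm)K-M|\ne\emptyset$. Therefore $|\beta_0K-G|\ne\emptyset$ for a bounded $\beta_0$. It follows that for a bounded $\beta$ and $B=\beta K$ we have
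\begin{equation}\label{B}
|B-mK|\ne\emptyset,\qquad |B-K-(r-1)G|\ne\emptyset.
\end{equation}

\medskip\noindent\emph{Step 2: bigness.}
Let $Y''\subset X''$ be the intersection of $r-1$ general members of the mobile part of $|G|$. Let $Y_0$ be its birational image in $X$ and let $Y$ be the normalization of $Y_0$. Then $\dim Y=q+1$. By generality, the effective divisors found in Step 1 restrict to effective divisors. We have
$$PK^{n-1}\le GK^{n-1}<\left(hr\left(\frac1n-\delta\right)+C\right)K^n<\frac{hr}{n}(1-\delta)K^n.$$
By Lemma \ref{Siu} the divisor $(1-\delta)K-P/h$ is big on $Y''$. Hence so is
$$K-M'-\frac\delta2K=\left((1-\delta)K-\frac Ph\right)+\frac{P+nmK-L}{h}+\left(\frac\delta2+\frac{b-nm}{h}\right)K,$$
because the last coefficient is positive. Now $K-M'=\pi^*A+E$, and its push-forward from the normalization of $Y''$ to $Y$ is the divisor $A_Y$ of Section 2. So $A_Y-\frac\delta2K$ is big. Thus $uA_Y-B$ is big for the bounded integer $u=\lceil2\beta/\delta\rceil$.

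\medskip\noindent\emph{Step 3: the remaining assumptions of Theorem \ref{BS}.}
The map given by $|G|$ is generically unramified. So the tangent space of a general $Y_0$ at a general point is a general subspace of dimension $q+1$. This shows that $\sigma_Y\ne0$. The differentials of a separating basis given by $|mK|$ generate $\Omega_Y$ generically. So by (\ref{B}) the ample divisor $B|_Y$ is separating.

Finally, $Y_0$ is a generically reduced component, of codimension $r-1$, of the zero scheme of $r-1$ sections of $G$. Their Koszul complex maps to $\cO_{Y_0}$. Dualizing into $\omega_X$ and restricting the top cohomology sheaf to $Y_0$, we obtain a map
$$\omega_{Y_0}={\mathcal E}xt^{r-1}(\cO_{Y_0},\omega_X)\to\cO_{Y_0}(K+(r-1)G).$$
It is an isomorphism at the generic point. The direct image of $\omega_Y$ is contained in $\omega_{Y_0}$, so we get an inclusion $\omega_Y\subset\cO_Y(K+(r-1)G)$. By (\ref{B}) we have $|B-K_Y|\ne\emptyset$.

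Theorem \ref{BS} now gives $p\le\gamma(q+1)u^2$.
\end{proof}

Let $\cE=\Omega_X\oplus\cO_X$ be Simpson's system of Hodge sheaves, whose Higgs field is the identity $\Omega_X\to\cO_X\otimes\Omega_X$. Its non-zero saturated subsystems are the sheaves $N\oplus\cO_X$ with $N\subset\Omega_X$ saturated.

\begin{Theorem}\label{MY-nef}
For every $n\ge 2$ there is a constant $p_0(n)$ with the following property. Let $X$ be a liftable $n$-fold in characteristic $p>p_0(n)$ with $K$ ample. If $\Omega_X\langle K/(n+1)^2\rangle$ is nef, then $\Omega_X\oplus\cO_X$ is a slope stable system of Hodge sheaves and
$$2(n+1)\,c_2(X)K^{n-2}\ge nK^n.$$
\end{Theorem}

\begin{proof}
The subsystem $\cO_X$ does not destabilize. For $0<q<n$ the inequality $\mu(N\oplus\cO_X)<\mu(\cE)$ is equivalent to $\mu(\Omega_X/N)>K^n/(n+1)$. Since
$$\frac1n-\frac1{(n+1)^2}-\frac1{n+1}=\frac1{n(n+1)^2},$$
it follows from Theorem \ref{slope} with $\delta=1/(2n(n+1)^2)$. Now apply Theorem \ref{Bogomolov}.
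\end{proof}

\begin{Example}\label{Szpiro}
Reductions of smooth compact ball quotients modulo large primes satisfy the assumptions of Theorem \ref{MY-nef} and give equality.

Liftability cannot be omitted. Following Szpiro \cite{Sz}, take a smooth non-isotrivial family $S\to C$ of curves, with base and fibres of genus at least $2$. Let $S_e$ be its pull-back by the $e$-th Frobenius morphism of $C$. Then $\Omega_{S_e}$ is an extension of nef line bundles, $K_{S_e}$ is ample, $c_2(S_e)$ is constant and $K_{S_e}^2\to\infty$. Let $X$ be the product of $\lfloor n/2\rfloor$ copies of $S_e$ and, for odd $n$, a curve of genus $2$. Then
$$\frac{(c_1^2-2c_2)K^{n-2}}{K^n}\longrightarrow\frac{2\lfloor n/2\rfloor}{n(n-1)}\ge\frac1n,$$
whereas (MY) says that the left hand side is at most $1/(n+1)$. By \cite{Ek2} the divisor $5K$ is very ample, so liftability is also needed in Theorem \ref{threefolds}.
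\end{Example}

\section{Threefolds}

In dimension three no positivity of the cotangent bundle is needed.

\begin{Theorem}\label{threefolds}
For every $m\ge1$ there is a constant $p_1(m)$ with the following property. If $X$ is a liftable threefold in characteristic $p>p_1(m)$ and $mK$ is very ample then
$$3K^3\le8\,c_2(X)K.$$
\end{Theorem}

In this section ``large'' means large in terms of $m$. By Theorem \ref{DI} the sheaf $\cO_X$ is $4$-regular with respect to $2mK$. So the embedding given by $|8mK|$ is projectively normal and its ideal sheaf is $5$-regular (see \cite[Section 1.8]{Laz}). Replacing $m$ by $8m$, we can assume that $H=mK$ embeds $X$ into a projective space as a subscheme defined by forms of degree at most $5$.

\subsection{Foliations of rank one}

\begin{Lemma}\label{rational}
If $p>(5d)^{4d}$ then $X$ is not covered by rational curves of $H$-degree at most $d$.
\end{Lemma}

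\begin{proof}
Set $\kappa=k(X)$. Let $z$ be a $\kappa$-point of the affine cone over $X$ lying over the generic point. A general linear projection $\rho$ of the cone to $\AA^4$ is \'etale at $z$. For $g=(g_1,\dots,g_d)\in(\AA^4)^d$, the arc $\rho(z)+g_1t+\dots+g_dt^d$ lifts uniquely to an arc $z(t)$ on the cone with $z(0)=z$. The coefficient of $t^i$ in $z(t)$ is polynomial in $g$ of degree at most $i$.

Let $\Sigma\subset\AA_\kappa^{4d}$ be defined by the vanishing of these coefficients for $d<i\le5d$. At a point of $\Sigma$, the degree $d$ truncation of $z(t)$ satisfies the equations of $X$ modulo $t^{5d+1}$, and hence identically. So it defines a morphism $\PP^1\to X$ sending $0$ to the generic point. Every such morphism of degree at most $d$ arises in this way.

Suppose that $X$ is covered by rational curves of degree at most $d$. Then the open subset $\Sigma^\circ\subset\Sigma$ of non-constant morphisms is non-empty. By B\'ezout's theorem the reduced $\kappa$-irreducible components of $\Sigma$ have degree at most $(5d)^{4d}$. Cutting by general hyperplanes over $\kappa$, we find a closed point of $\Sigma^\circ$ of degree less than $p$. Its residue field is separable over $\kappa$. Spreading out, we obtain a family of non-constant morphisms $\PP^1\times U\to X$ which is \'etale on $\{0\}\times U$. Its members are free rational curves. This contradicts the ampleness of $K$.
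\end{proof}

Let $\cO(-M)\subset T_X$ be a saturated line subsheaf. It is a subbundle outside a closed subset $Z$ of codimension at least $2$.

\begin{Lemma}\label{degree}
For large $p$ we have $MK^2\ge-K^3/100$.
\end{Lemma}

\begin{proof}
Assume the contrary. Sending a local generator $v$ to $v\wedge v^p$ defines a map $\cO(-(p+1)M)\to\bigwedge^2T_X$. The sheaf $\Omega_X^2(3H)$ is globally generated, so $\bigwedge^2T_X$ embeds into a sum of copies of $\cO(3H)$. Comparing degrees, we see that the map is zero for $p\ge300m$. So $\cO(-M)$ is a $1$-foliation.

Let $\rho:X\to V$ be the quotient. Outside $\rho(Z)$ the variety $V$ is smooth, and there $\rho^*K_V=K+(p-1)M$ (see \cite{Ek1}). The Frobenius morphism factors through $\rho$, so $V$ has an ample divisor $K'$ with $\rho^*K'=pK$.

Let $C$ be the intersection of two general members of $|H|$. It avoids $Z$. By the Miyaoka--Mori theorem \cite[Theorem II.5.8]{Ko}, through every point of $\rho(C)$ there is a rational curve $R$ with
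$$K'R\le\frac{6p\,KC}{-(K+(p-1)M)C}\le\frac{6p}{(p-1)/100-1}\le1000.$$
The reduced preimage $R'$ of $R$ is rational and has degree at most $p$ over $R$. So $KR'\le1000$. This contradicts Lemma \ref{rational} for $d=1000m$.
\end{proof}

The next lemma replaces the cone theorem for foliations. The idea of counting sections on formal leaves comes from \cite{BM}.

\begin{Lemma}\label{Wronskian}
For large $p$ a positive multiple of $3K+M$ is globally generated outside $Z$. In particular, a positive multiple of $4K+M$ is linearly equivalent to a prime divisor.
\end{Lemma}

\begin{proof}
Fix $j_1\ge\max(5,m)$ such that
$$(j+1)+j+\dots+(j-m+2)>\tfrac34jm+1\quad\hbox{for all }j\ge j_1.$$
Set $J=2^mj_1$, $\lambda=mJ+2$ and $w=6\lambda m$, and assume $p>w$.

Let $x\notin Z$ and let $v$ generate $\cO(-M)$ near $x$. Then
$$u\mapsto\sum_{i<p}(v^iu)(x)\,t^i/i!$$
is a surjective ring homomorphism $\cO_{X,x}\to k[t]/t^p$. It defines the \emph{order} of a form. We claim that for some $j_0\le J$ there is a form of degree $j_0$ whose order $a$ satisfies $\frac34j_0m<a<\lambda$.

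Suppose not. Let $h$ be the Hilbert function of the subscheme $\Gamma\subset X$ corresponding to $k[t]/t^\lambda$. Then $h(j)$ is the number of orders less than $\lambda$ attained in degree $j$. So $h(j)\le\frac34jm+1<\lambda$ for $j\le J$. Since $h$ increases strictly until it reaches $\lambda$, we also have $h(j)\ge j+1$. So for $j_1\le j\le J$ the Macaulay representation of $h(j)$ has the form
$$h(j)=(j+1)+j+\dots+(j-d_j+2)+e_j,$$
with $1\le d_j<m$ and $0\le e_j\le j-d_j$.

Macaulay's theorem \cite[Section 4.2]{BH} says that $h(j+1)\le h(j)+d_j$. So the pairs $(d_j,e_j)$ are lexicographically non-increasing, and two consecutive pairs are equal exactly when the growth is maximal. If they always decreased, $d_j$ would drop between $j$ and $2j$ for each $j$. This is impossible by the choice of $J$. So the growth is maximal at some $j\ge5$.

By Gotzmann's persistence theorem \cite[Section 4.3]{BH}, the forms of degree $j$ vanishing on $\Gamma$ define a scheme of dimension $1$ and degree $d_j<m$. Since $j\ge5$, this scheme lies in $X$. But every curve on $X$ has $H$-degree at least $m$. This proves the claim.

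There are also linear forms of orders $0$ and $1$. For $0\le i\le w$ write $i=i'a+i''$ with $0\le i''<a$. Then
$$i'j_0+i''\le\frac{4w}{3m}+\lambda=9\lambda.$$
So products of our forms give sections $u_0,\dots,u_w$ of $9\lambda H$ of orders $0,\dots,w$. Their Wronskian $\det(v^iu_l)_{0\le i,l\le w}$ does not vanish at $x$. It is a global section of
$$9\lambda(w+1)H+\binom{w+1}{2}M=\binom{w+1}{2}(3K+M).$$
This proves the first assertion. It follows that a multiple of $4K+M$ embeds $X\setminus Z$, so the second assertion follows from Bertini's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{threefolds}}

Every numerical class can be written as $xK+D^\perp$ with $D^\perp K^2=0$. By the Hodge index theorem,
$$|D^\perp|=\bigl(-(D^\perp)^2K/K^3\bigr)^{1/2}$$
is a seminorm. Assume that $3K^3>8c_2(X)K$ and that $p$ is large.

Let $0=\cE_0\subset\dots\subset\cE_s=\cE$ be the Harder--Narasimhan filtration of the system $\cE=\Omega_X\oplus\cO_X$. Let $r_j$ be the rank of $\cE_j/\cE_{j-1}$, and write
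$$D_j=c_1(\cE_j)-\frac{\rk\cE_j}{4}K=x_jK+D_j^\perp,\qquad y_j=|D_j^\perp|.$$
Our assumption says that $2\ch_2(\cE)K>K^3/4$. By Theorem \ref{Bogomolov}, the $j$-th quotient satisfies $2\ch_2K\le c_1^2K/r_j$. Summing, we get $\sum(D_j-D_{j-1})^2K/r_j>0$. By the triangle inequality,
$$\sum_j\frac{(y_j-y_{j-1})^2-(x_j-x_{j-1})^2}{r_j}<0.$$

The numbers $a_j=(x_j-x_{j-1})/r_j$ decrease, and $x_j=y_j=0$ for $j=0,s$. Using $Y^2-X^2\ge2X(Y-X)$ and summation by parts, the last sum is at least
$$2\sum_{0<j<s}(a_j-a_{j+1})(y_j-x_j).$$
So $x_j>y_j$ for some $0<j<s$. Write $\cE_j=N\oplus\cO_X$ and use the notation of Section 4. Since $x_j>0$, the rank $q$ of $N$ is $1$ or $2$.

Set $B=(5m+2)K$. Recall that $|iK|\ne\emptyset$ for $i\ge3m+2$. So $B$ is separating and $|B-K_Y|\ne\emptyset$, both for $Y=X$ and for a general $Y\in|H|$.

\medskip\noindent\emph{The case $q=1$} (cf.\ \cite[Proposition 6.1]{La3}).
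Here $D_j=A-K/2$ satisfies $D_jK^2>0$ and $D_j^2K>0$. So it is big on a general $Y\in|H|$, on which also $\sigma_Y\ne0$. For large $p$ this contradicts Theorem \ref{BS} with $u=2(5m+2)$.

\medskip\noindent\emph{The case $q=2$.}
Here $(\Omega_X/N)^*=\cO(-M)$ is a saturated line subsheaf of $T_X$, and $D_j=K/4-M$. Set $\mu=MK^2/K^3$. Then $x_j=\frac14-\mu$, and by Lemma \ref{degree} we have $-0.01\le\mu<0.25$.

By Lemma \ref{Wronskian} we can apply Lemma \ref{Diskant} to the ample divisor $K$, to $L=4K+M$ and to $\tau=1/4.9$. In its notation,
$$a=4+\mu,\qquad a^2-b=y_j^2,\qquad1-\tau a=\frac{0.9-\mu}{4.9}.$$
The bounds on $\mu$ give $a\ge3.99$, $0.9-\mu>0.65$ and $0.9-\mu\ge3.5\,x_j$. Hence
$$a^2(1-\tau a)^3\ge\frac{3.99^2\cdot0.65\cdot3.5^2}{4.9^3}\,x_j^2>x_j^2>a^2-b.$$
So $K-\tau L$ is big. Equivalently, $4.9K-L=A-K/10$ is big. For large $p$ this contradicts Theorem \ref{BS} with $Y=X$ and $u=10(5m+2)$. \qed

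\begin{Remark}
Let $X$ be a smooth complex variety with $K$ ample. Spread it out over a ring that is smooth over $\mathbb Z$. The geometric closed fibres are then liftable. Very ampleness of $mK$ and ampleness of $\Omega_X\langle K/(n+1)^2\rangle$ are open conditions. So Theorems \ref{threefolds} and \ref{MY-nef} give (MY) for $X$, with no use of analysis, whenever $n=3$ or $\Omega_X$ is nef.
\end{Remark}

\begin{thebibliography}{LSZ}

\bibitem[Ba]{Ba} C. M. Barton, Tensor products of ample vector bundles in characteristic $p$, \emph{Amer. J. Math.} 93 (1971).

\bibitem[BM]{BM} F. Bogomolov, M. McQuillan, Rational curves on foliated varieties, in: \emph{Foliation theory in algebraic geometry}, Springer, 2016.

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre, M. Jonsson, Differentiability of volumes of divisors and a problem of Teissier, \emph{J. Algebraic Geom.} 18 (2009).

\bibitem[BH]{BH} W. Bruns, J. Herzog, \emph{Cohen--Macaulay rings}, revised edition, Cambridge University Press, 1998.

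\bibitem[DI]{DI} P. Deligne, L. Illusie, Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham, \emph{Invent. Math.} 89 (1987).

\bibitem[Ek1]{Ek1} T. Ekedahl, Foliations and inseparable morphisms, \emph{Proc. Sympos. Pure Math.} 46, Part 2 (1987).

\bibitem[Ek2]{Ek2} T. Ekedahl, Canonical models of surfaces of general type in positive characteristic, \emph{Publ. Math. IH\'ES} 67 (1988).

\bibitem[F1]{F1} \emph{Polystability of the tangent sheaf of K-semistable Fano varieties}, arXiv:2612.20209.

\bibitem[F2]{F2} \emph{Semistability of the tangent sheaf and its canonical extension on K-semistable Fano varieties}, arXiv:2612.20645.

\bibitem[HH]{HH} M. Hochster, C. Huneke, Infinite integral extensions and big Cohen--Macaulay algebras, \emph{Ann. of Math.} 135 (1992).

\bibitem[Jo]{Jo} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.

\bibitem[Ka]{Ka} T. Kawakami, Bogomolov--Sommese vanishing and liftability for surface pairs in positive characteristic, arXiv:2108.03768.

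\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[LSZ]{LSZ} G. Lan, M. Sheng, K. Zuo, Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups, \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem[La1]{La1} A. Langer, Semistable modules over Lie algebroids in positive characteristic, \emph{Doc. Math.} 19 (2014).

\bibitem[La2]{La2} A. Langer, Bogomolov's inequality for Higgs sheaves in positive characteristic, \emph{Invent. Math.} 199 (2015).

\bibitem[La3]{La3} A. Langer, Bogomolov's inequality and Higgs sheaves on normal varieties in positive characteristic, arXiv:2210.08767.

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c{t}\u{a}, Convex bodies associated to linear series, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).

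\bibitem[Mi]{Mi} Y. Miyaoka, On the Chern numbers of surfaces of general type, \emph{Invent. Math.} 42 (1977).

\bibitem[Mu]{Mu} M. Musta\c{t}\u{a}, The non-nef locus in positive characteristic, in: \emph{A celebration of algebraic geometry}, Clay Math. Proc. 18, 2013.

\bibitem[Si]{Si} C. Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization, \emph{J. Amer. Math. Soc.} 1 (1988).

\bibitem[Sz]{Sz} L. Szpiro, Sur le th\'eor\`eme de rigidit\'e de Parsin et Arakelov, \emph{Ast\'erisque} 64 (1979).

\bibitem[Ya]{Ya} S.-T. Yau, Calabi's conjecture and some new results in algebraic geometry, \emph{Proc. Nat. Acad. Sci. USA} 74 (1977).

\bibitem[Zh]{Zh} L. Zhang, Frobenius stable pluricanonical systems on threefolds of general type in positive characteristic, arXiv:2010.08897.

\end{thebibliography}

\end{document}
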